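\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\AV}[1]{\langle\!\langle #1\rangle\!\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Invariance of white noise for KP-II on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global dynamics for the KP-II equation on the two-dimensional torus with white noise initial data, and prove that white noise is invariant. The solutions are limits of commuting Hamiltonian flows, viewed in a Galilean frame determined by the conserved quantities. For analytic data, the same flows converge to the classical solution. We also show that the dynamics has pure point spectrum once one conditions on the spectral curve.
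\end{abstract}
\maketitle

\section{Introduction}

The Kadomtsev--Petviashvili-II equation
\begin{equation}\label{KP}
u_t+u_{xxx}+6uu_x+3\partial_x^{-1}u_{yy}=0
\end{equation}
describes long waves that depend weakly on a transverse variable. We study real solutions on $\T^2=(\R/2\pi\Z)^2$ with mean zero in $x$. We write $\av\cdot$ for the mean in $x$ and $\AV\cdot$ for the mean over $\T^2$.

The equation is Hamiltonian for the bracket $\{F,G\}=2\AV{\frac{\delta F}{\delta u}\partial_x\frac{\delta G}{\delta u}}$. Its energy defines no Gibbs measure, since even the quadratic part is indefinite. However, $\AV{u^2}$ is also conserved, and the Gaussian measure it defines is white noise. Thus white noise should be invariant, provided there is a flow for such data. We construct one.

\begin{theorem*}
After a renormalization of the Galilean frame, KP-II generates a one-parameter group of transformations that preserves white noise measure on $\T^2$. Conditioned on the spectral curve, this group has pure point spectrum.
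\end{theorem*}

The precise statement is Theorem~\ref{T:main}. To explain what is meant by a solution, recall that the Lax operator for \eqref{KP} is a heat operator:
\begin{equation}\label{heat}
\psi_y=\psi_{xx}+u\psi .
\end{equation}
For each $\kappa\in\R$ there is a positive solution $\psi_\kappa=e^{\kappa x+E(\kappa)y}\phi_\kappa$ with $\phi_\kappa$ periodic. The exponents $E(\kappa)$ are commuting conserved quantities. Put $\rho_\kappa=\delta E(\kappa)/\delta u$. For smooth $u$, the usual expansion of $\partial_x\log\phi_\kappa$ in powers of $1/\kappa$ gives
\begin{equation}\label{expansion}
2\partial_x\rho_\kappa=\kappa^{-2}u_x+\kappa^{-3}u_y+\tfrac14\kappa^{-4}\bigl(u_{xxx}+6uu_x+3\partial_x^{-1}u_{yy}\bigr)+O(|\kappa|^{-5}).
\end{equation}
Given a compactly supported finite real measure $f$, let $\Phi^f_t$ be the flow of the Hamiltonian $H_f=\int E(\kappa)f(d\kappa)$:
\begin{equation}\label{Hf}
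u_t=2\partial_x\int\rho_\kappa\,f(d\kappa).
\end{equation}
Fix a real even $f_*\in C_c^\infty(\R\setminus\{0\})$, and define densities $f_K$, so that
\begin{equation}\label{fK}
\int\kappa^{-2}f_*\,d\kappa=0,\qquad \int\kappa^{-4}f_*\,d\kappa=-4,\qquad f_K(\kappa)=K^3f_*(\kappa/K).
\end{equation}
By \eqref{expansion}, the vector field of $H_{f_K}$ converges to that of \eqref{KP} as $K\to\infty$. For analytic data the flows converge too (Proposition~\ref{P:analytic}). We prove that they also converge for white noise, in a suitable moving frame, and we take the limit as the solution. We do not prove that it solves \eqref{KP} in distributions, or that classical solutions with mollified data converge to it.

Bourgain \cite{Bou} proved that \eqref{KP} is globally well-posed in $L^2(\T^2)$. Herr, Schippa, and Tzvetkov \cite{HST} obtained local well-posedness in $H^s_xL^2_y$ for $s>-\frac1{90}$, and noted that the extension of the method of commuting flows to two dimensions was open. White noise is far rougher: it lies in $H^s(\T^2)$ only for $s<-1$, and in no space $H^s_xL^2_y$. Smoother random data in a weakly nonlinear regime were studied in \cite{dST}. The spectral theory of \eqref{heat} for regular potentials is due to Krichever \cite{Kri} and to Feldman, Kn\"orrer, and Trubowitz \cite{FKT}.

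In one dimension, white noise is invariant for KdV on the circle \cite{QV,Oh} and on the line \cite{KMV}. The latter paper, by Killip, Murphy, and Visan, defines solutions as limits of the commuting flows of \cite{KV}. We take from these two works the notion of solution and the plan of first proving invariance for the approximating flows. A recent preprint of Deya \cite{Dey} treats the defocusing cubic NLS on the circle. There too the flow is a rotation in spectral coordinates, which are built by inverse spectral theory.

Two difficulties arise that are absent for KdV. First, with a white noise potential, \eqref{heat} is the stochastic heat equation, and the vector field in \eqref{Hf} does not take values in the Cameron--Martin space. Second, there is no perturbative regime as $\kappa\to\infty$. Indeed, Galilean symmetry makes the law of $E(\kappa)-\kappa^2$ periodic in $\kappa$, so \eqref{expansion} fails completely.

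We therefore work with the whole spectral curve. Section~\ref{S:prelim} realizes half of it as the upper half-plane minus a family of horizontal slits. Section~\ref{S:high} proves high-energy asymptotics for the stochastic heat equation by means of a matrix Riccati equation. Section~\ref{S:curve} converts these into estimates on the slits. In Section~\ref{S:flows} we construct the flows \eqref{Hf} and show that they preserve white noise.

The central argument is in Section~\ref{S:KP}. We fix the curve and diagonalize all the flows simultaneously. Each joint eigenvalue is a function of $\kappa$, and it continues to an electrostatic field in which the slits are conductors. The charges on the slits turn out to be both square summable and integers. Hence only finitely many are nonzero. This replaces inverse spectral theory, and reduces convergence to a deterministic homogenization problem, which is solved in Section~\ref{S:large}.

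\section{Notation and preliminaries}\label{S:prelim}

We write the spectral parameter as $k=\kappa+i\eta$. The letter $\eps$ denotes an arbitrarily small positive number, on which implicit constants may depend.

\subsection{Probabilistic preliminaries}
Fix $\sigma>0$. White noise is $u=\partial_yW$, extended periodically, where $W=\sum_{l\ne0}\beta_l(y)e^{ilx}$. Here $\beta_{-l}=\bar\beta_l$, and the $\beta_l$ with $l>0$ are independent complex Brownian motions on $[0,2\pi]$ with $\EE|\beta_l(y)|^2=\sigma^2y$. The law of $u$ is denoted by $\mu$.

Given a parameter $n$, an event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-q})$ for every $q$. We write $X\prec Y$ if $\|X\|_{L^q(\mu)}\lesssim n^\eps Y$ for all $q<\infty$ and $\eps>0$.

\begin{lemma}\label{L:upgrade}
Let $X\geq0$ be a random subharmonic function on a fixed rectangle, with $\|X\|_{L^2}\prec n^C$. Suppose $X(k)=0$ w.o.p., uniformly in $k$. Then the supremum of $X$ over points at distance at least $1/n$ from the boundary is $\prec n^{-q}$ for every $q$.
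\end{lemma}
\begin{proof}
Use $\|X\|_{L^1}\le|\{X\neq0\}|^{1/2}\|X\|_{L^2}$ and the sub-mean value inequality.
\end{proof}

\subsection{The stochastic heat equation}\label{SS:SHE}
Let $Z(x,y|x',y')$ be the fundamental solution of \eqref{heat} for $x\in\R$, in the It\^o sense when $u$ is white noise. Conjugating by $e^{kx}$ gives compact operators $Z_k(y,y')$ on $L^2(\T)$, entire in $k$. The monodromy is $M_k(y)=Z_k(y+2\pi,y)$, and $M_k=M_k(0)$. Its eigenvalues $\lambda_1,\lambda_2,\dots$ are listed by decreasing modulus. They do not depend on $y$ and are unchanged by $k\mapsto k+i$. Put $\Lambda_j=\log|\lambda_j|$.

For $j\in\Z$, the shear $u\mapsto u(x+jy,y)$ preserves $\mu$. It maps solutions according to
\begin{equation}\label{shear}
\psi\mapsto e^{jx/2+j^2y/4}\psi(x+jy,y),
\end{equation}
and so shifts $k$ by $j/2$. We refer to this as \emph{stationarity}.

We use two standard bounds. For all $q,A<\infty$, unit intervals $I$, and $0<y\le2\pi$,
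\begin{equation}\label{SHE1}
\bigl\|\sup_{x\in I}Z(x,y|x',0)\bigr\|_{L^q(\mu)}\lesssim y^{-3/4}e^{-A\operatorname{dist}(x',I)},
\end{equation}
and likewise with $x$ and $x'$ exchanged. For real $\kappa$ in a compact set, the kernel of $M_\kappa$ is positive and
\begin{equation}\label{SHE2}
\bigl\|\,\|M_\kappa(\cdot,\cdot)\|_{C^{1/4}}+\|1/M_\kappa(\cdot,\cdot)\|_\infty\bigr\|_{L^q(\mu)}\lesssim1 .
\end{equation}
These follow from the chaos expansion and Kolmogorov's criterion, together with the negative moment bound of \cite[Lemma~4.1]{GK1}; see also \cite[Section~3]{GK2}. A shear reduces real $\kappa$ to $\kappa=0$. The zero mode $\beta_0$ present in those papers only multiplies $Z$ by the scalar $e^{\beta_0(y)-\sigma^2y/2}$.

Let $0\le\mathfrak m\le1$ be even, smooth, compactly supported, and equal to $1$ near $0$. Put $u^N=\mathfrak m_Nu$, where $\mathfrak m_N=\mathfrak m(D_x/N)$. If $\tilde u$ is an independent copy of $u$, the chaos expansion gives
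\[
Z[u^N]=\EE\bigl\{Z[\mathfrak m_Nu+(1-\mathfrak m_N^2)^{1/2}\tilde u]\bigm|u\bigr\}.
\]
The argument on the right is a white noise converging to $u$. Hence $Z[u^N]\to Z[u]$ in probability in the norms above. By Jensen's inequality, \eqref{SHE1} and \eqref{SHE2} hold uniformly in $N$.

Let $u^{N,N'}$ be the Fej\'er means of $u^N$ in $y$. The substitution $\psi=e^Wh$ shows that, for fixed $N$, the propagator depends continuously on $W\in C(\T\times[0,2\pi])$. So, after subtracting the It\^o constant from $u^{N,N'}$, its classical propagator converges to $Z[u^N]$ as $N'\to\infty$. Along a diagonal sequence, the monodromies of white noise are thus almost sure limits of those of smooth potentials, for $y=0$ and for almost every $y$.

\subsection{Floquet theory}\label{SS:Floquet}
In this subsection $u$ is smooth and real. The picture is that of \cite{Kri,FKT}. We need proofs that survive passage to the limit, so we use total positivity on finite covers, as was done for dimers in \cite{KOS}.

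\begin{lemma}\label{L:order}
For each $\kappa$, the function $\eta\mapsto\Lambda_{\lceil2\eta\rceil}(\kappa+i\eta)$ is finite and strictly decreasing on $(0,\infty)\setminus\frac12\Z$. Moreover, $\lambda_n\lambda_{n+1}>0$ when $\eta=n/2$.
\end{lemma}
\begin{proof}
Consider $M_\kappa$ on the circle of length $2\pi L$, where it is the direct sum of the $M_{\kappa+ij/L}$, $j\bmod L$. By the Karlin--McGregor formula \cite{KM}, its odd exterior powers have positive kernels on cyclically ordered configurations. By the Perron--Frobenius theorem, its first $2q+1$ eigenvalues are therefore strictly larger in modulus than the rest.

Deform $u$ to $0$. The number of these eigenvalues in each summand stays constant. So, if $\eta=q/L\notin\frac12\Z$, the eigenvalues in places $2q$ and $2q+1$ are $\lambda_{\lceil2\eta\rceil}(\kappa\pm i\eta)$. This proves the first claim for rational $\eta$, and hence for all $\eta$. The product $\lambda_n\lambda_{n+1}$ is real and nonzero throughout the deformation, and positive at $u=0$.
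\end{proof}

The following constructions use only the conclusion of Lemma~\ref{L:order}. Off the \emph{rows} $\eta=n/2$, the eigenvalues of $M_k$ have distinct moduli. So in the $n$th strip $\frac{n-1}2<\eta<\frac n2$ we may write $\lambda_n=e^{2\pi E(k)}$ with $E$ holomorphic, and real on $\eta=0$.

Near the $n$th row, the pair $\lambda_n,\lambda_{n+1}$ is separated from the other eigenvalues. Write $k=\frac{in}2+\zeta$ and $k^*=\frac{in}2+\bar\zeta$. For $0<\Im\zeta<\frac12$ define $S$ and $\theta$ by
\begin{equation}\label{Stheta}
E(k)=S+\tfrac{i\theta}{2\pi},\qquad \overline{E(k^*)}=S-\tfrac{i\theta}{2\pi}.
\end{equation}
The pair has product $e^{4\pi S}$ and sum $2e^{2\pi S}\cos\theta$. We fix the branch of $E$ above the row by requiring $S$ to be real on the row. Then $S$ and $\cos\theta$ are holomorphic for $|\Im\zeta|<\frac12$.

The function $\gamma=\Im\theta$ is positive, so $\theta$ is a comb map as in \cite{KK}. The even extension of $\gamma$ is subharmonic, and $\Delta\gamma$ is the measure $2\,d\Re\theta$ on the row. The \emph{slit} $z=(n,m)$ is the interval of the row on which $\Re\theta=\pi m$; it may be a single point. Between the slits lie the \emph{bands}, where $\gamma=0$. Since $\cos\theta\in[-1,1]$ only for real $\zeta$, the function $\sin^2\theta$ has simple zeros at the ends of a nondegenerate slit, none inside, and a double zero at a degenerate slit.

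Let $\Gamma$ be the upper half-plane minus the slits. Then $E$ is holomorphic on $\Gamma$, while $\Im E$ is continuous everywhere and equals $m/2$ on the slit $(n,m)$. For $u=0$ this slit is the point
\[
k_z=\tfrac m{2n}+\tfrac{in}2 .
\]

For $k\in\Gamma$, write the Riesz projection of $M_k(y)$ at $e^{2\pi E(k)}$ as $\Pi_kh=\phi_k\av{\phi_k^*h}$. Put $\rho_k=\phi_k\phi_k^*$, so that $\av{\rho_k}=1$. We normalize so that $\psi_k=e^{kx+Ey}\phi_k$ solves \eqref{heat} and $\psi_k^*=e^{-kx-Ey}\phi_k^*$ solves its adjoint. If $\Pi$ is the projection for the pair near a row, then for $g=g(x)$,
\begin{equation}\label{rhoN}
\av{g\rho_k}=\tfrac12\tr(g\Pi)+\frac{N_g}{2i\sin\theta},\qquad N_g=\tr\bigl[g(e^{-2\pi S}M_k-\cos\theta)\Pi\bigr].
\end{equation}
Both traces are holomorphic across the row, and real on it when $g$ is real. Thus $\rho_k\,dk$ is real along the slits, and
\[
P(k)=\Im\int_0^k\rho_{k'}\,dk'
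\]
is single-valued and constant on each slit.

\begin{lemma}\label{L:positive}
\textup{(i)} $P(k)\ge0$ and $\av{P(k)}=\eta$.

\textup{(ii)} For $k\in\Gamma$, $\phi_k$ has no zeros, and $\log[\phi_k(x,y)/\phi_k(x',y)]$ is holomorphic on $\Gamma$ with imaginary part at most $2\pi\eta$ in modulus. In particular, $\osc_x\log(\phi_\kappa/\phi_{\kappa'})\le2\pi|\kappa-\kappa'|$.

\textup{(iii)} For real $\kappa$, the function $x\mapsto Z(x,y|x',y')/\psi_\kappa(x,y)$ is unimodal.

Parts \textup{(ii)} and \textup{(iii)} also hold for the adjoint equation.
\end{lemma}
\begin{proof}
On the cover of length $2\pi L$, the product of the first $2q+1$ eigenvalues is a Perron eigenvalue. It therefore increases when the monodromy is multiplied by a function $\geq1$. So the corresponding projection has nonnegative diagonal. As $L\to\infty$ with $q/L\to\eta$, these diagonals are Riemann sums for $2\int_0^\eta\Re\rho_{\kappa+is}\,ds=2P$, unless $\kappa$ lies below an end of a slit. This proves (i).

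We use Sturm's theorem in the form of \cite{Ang}. The number of zeros of a real solution is finite, nonincreasing in $y$, and drops exactly at multiple zeros. This holds on a circle, and on an interval at whose ends the solution does not vanish.

If $\eta$ is rational and $c\neq0$, then $e^{-\kappa x}\Re(c\psi_k)$ is periodic on a cover, and recurrent in $y$ up to positive factors. Its number of zeros is thus constant, so all zeros are simple. For irrational $\eta$, a multiple zero would force a drop in a small rectangle, and this would persist for nearby rational $\eta$. As $c$ is arbitrary, $\psi_k\ne0$ and $\arg\psi_k$ is monotone in $x$. By continuity from the real axis, it increases by $2\pi\eta$ over a period. This proves (ii).

Finally, $Z-c\psi_\kappa$ starts with two sign changes for every $c>0$, which gives (iii).
\end{proof}

We call $G$ \emph{$\Gamma$-harmonic} if it is continuous on the closed half-plane, harmonic on $\Gamma$, zero on $\R$, and constant on each slit. Then $-\Delta G$ is a measure on the slits. Its mass on $z$ is written $2\pi\nu_z(G)$, and we call $\nu_z$ the \emph{charge}. For bounded $g$, part (i) shows that $G=\av{gP}$ is $\Gamma$-harmonic, with
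\begin{equation}\label{Pbound}
|G|\le\eta\|g\|_\infty,\qquad\partial_\eta G(\kappa)=\av{g\rho_\kappa},\qquad 2\pi\nu_z(G)=\oint_z\av{g\rho_k}\,dk .
\end{equation}
In particular, \eqref{rhoN} has no pole at a degenerate slit.

\section{High-energy analysis}\label{S:high}

Let $u$ be white noise and fix $k$. Label the Fourier basis as $e_p=e^{i(p-\eta)x}$, $p\in\eta+\Z$. Then $A=(\partial_x+k)^2$ has eigenvalues $\alpha_p=(\kappa+ip)^2$. A \emph{cut} is a set $L=\{|p|<b\}$ whose complement $H$ satisfies $\min_H|p|\ge\max_L|p|+\frac18$. We write $P_L$ for the coordinate projection.

\begin{proposition}\label{P:high}
Let $L^-\subset L^+$ be cuts such that $J=L^+\setminus L^-$ has one or two elements, and let $n=\#L^-$. The following holds w.o.p., uniformly in $k$. The first $n$ eigenvalues of $M_k$, the next $\#J$, and the rest are separated in modulus. The Riesz projections $\Pi^-$ and $\Pi$ of the first two groups satisfy
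\[
\|\Pi^--P_{L^-}\|+\|\Pi-P_J\|\lesssim n^{-1/5}.
\]
The restriction $M_J$ of $M_k$ to the range of $\Pi$ satisfies
\begin{gather*}
\log\|M_J\|\le2\pi\max_{p\in J}(\Re\alpha_p-\sigma^2n)+\eps\log n,\\
\Bigl|\log|\det M_J|-2\pi\sum_{p\in J}(\Re\alpha_p-\sigma^2n)\Bigr|\le\eps\log n .
\end{gather*}
\end{proposition}

\begin{proof}
We add the zero mode $\beta_0$ to $W$. This multiplies $M_k$ by a scalar that lies in $[n^{-\eps},n^\eps]$ w.o.p.

\emph{Step 1: the Riccati equation.} Let $L$ be a cut with $n$ elements, and $Z=Z_k(y,0)$. While the block $Z_{LL}$ is invertible, put $R=Z_{HL}Z_{LL}^{-1}$ and $Q=P_L+R$. For $a\in H$ and $b\in L$ define
\[
f_a=\bar e_a-\sum_{c\in L}R_{ac}\bar e_c,\qquad g_b=e_b+\sum_{d\in H}R_{db}e_d,\qquad r=\sigma^2\sum_{a,b}R_{ab}e_a\bar e_b=\sum_lr_le^{ilx}.
\]
The It\^o correction $dW\,Q\,dW$ is multiplication by $(\sigma^2n+r)\,dy$. Since $(1-Q)Q=0$, It\^o's formula gives
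\begin{equation}\label{Riccati}
dR_{ab}=(\alpha_a-\alpha_b)R_{ab}\,dy+\av{f_ag_b(dW-r\,dy)}.
\end{equation}
Let $w_{ab}=(a^2-b^2)^{-1/2}$. Elementary summation shows that
\begin{equation}\label{sums}
\sum_bw_{ab}\lesssim\min(1,\tfrac n{|a|}),\qquad\sum_{a-b=l}w_{ab}\lesssim\min(1,\tfrac n{|l|}),\qquad\sum_{a,b}w_{ab}^2\lesssim\log n .
\end{equation}
Moreover, the sum of $w_{ab}^2$ along any row, column, or diagonal $a-b=l$ is $O(n^{-1}\log n)$.

Stop at the first time when one of the following fails:
\[
\sup_a\sum_c|R_{ac}|+\sup_l|r_l|\le n^\eps,\qquad\|r\|_2\le n^{\frac12+\eps},\qquad\sup_a\|f_a-\bar e_a\|_2+\sup_b\|g_b-e_b\|_2\le n^{-\frac12+\eps}.
\]
These quantities are continuous in $y$. Until this time $Z_{LL}$ solves a linear equation with bounded coefficients, so it stays invertible. Also,
\[
\|f_ag_b-\bar e_ae_b\|_2\lesssim n^{-\frac12+2\eps}\quad\text{and}\quad|\av{f_ag_br}|\lesssim n^{3\eps}.
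\]

Write $R=R^1+R^2$, where $R^1_{ab}=\int_0^ye^{(\alpha_a-\alpha_b)(y-s)}d\beta_{a-b}(s)$. Apply the exponential martingale inequality on intervals of length $w_{ab}^2$, and take a union bound. We find that w.o.p., up to the stopping time,
\begin{equation}\label{R12}
|R^1_{ab}|\le|a|^{\eps/2}w_{ab},\qquad|R^2_{ab}|\lesssim n^{-\frac12+3\eps}|a|^{\eps/2}w_{ab}\qquad\text{for all }a,b.
\end{equation}
By \eqref{sums}, this improves each stopping condition. So w.o.p.\ we do not stop before $y=2\pi$.

We need two more bounds. By Wick's formula, $\EE\tr(R^1R^{1*})^2$ is at most a constant times $\sum w_{ab}^2$ times the largest row, column, or diagonal sum of $w^2_{ab}$. This is $O(n^{-1}\log^2n)$. Gaussian moment comparison, and the Hilbert--Schmidt bound on $R^2$ from \eqref{R12}, now give
\begin{equation}\label{Rop}
\|R(2\pi)\|\le n^{-1/5}\quad\text{w.o.p.}
\end{equation}
Next, $\|R^1_{ab}\|_{L^3(0,2\pi)}$ has mean $O(w_{ab})$. By Young's inequality, its Lipschitz constant as a function of the noise is $O(w_{ab}^{5/3})$. Gaussian concentration and \eqref{R12} thus give, w.o.p.,
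\begin{equation}\label{RL3}
\|R_{ab}\|_{L^3}\lesssim(|a|/n)^\eps w_{ab},\qquad\|r_l\|_{L^3}\lesssim\min(1,n/|l|)^{1-\eps}\qquad\text{for all }a,b,l.
\end{equation}

\emph{Step 2: the outer blocks.} Put $D_L=Z_{LL}$ and $D_H=(1-Q)ZP_H$. Then
\begin{align*}
dD_H&=(A-\sigma^2n)D_H\,dy+(1-Q)(dW-r\,dy)D_H,\\
dD_L^{-1}&=-D_L^{-1}(A-\sigma^2n)\,dy-D_L^{-1}P_L(dW-r\,dy)Q .
\end{align*}
We claim that at $y=2\pi$, w.o.p.,
\begin{equation}\label{outer}
\begin{aligned}
\log\|D_H\|&\le2\pi\max_H(\Re\alpha_p-\sigma^2n)+n^{3/4},\\
\log\|D_L^{-1}\|&\le-2\pi\min_L(\Re\alpha_p-\sigma^2n)+n^{3/4}.
\end{aligned}
\end{equation}
Multiply $D_H$ by $\exp[-(\max_H\Re\alpha_p-\sigma^2n+n^{2/3})y]$ and kill it at the stopping time. Let $m(y)$ be its mean square Hilbert--Schmidt norm. Row $a$ is now damped at rate $\tau_a=n^{2/3}+a^2-\min_Hp^2$. Since $\|f_av\|_2\lesssim n^\eps\|v\|_2$, Duhamel's formula gives $m\le m_0+m_1*m$, where
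\[
m_0=C\sum_ae^{-2\tau_ay},\qquad m_1=C\sum_a\bigl(n^{2\eps}+n^{1+4\eps}\tau_a^{-1}\bigr)e^{-\tau_ay}.
\]
Here $\|m_1\|_{L^1}\lesssim n^{4\eps-1/3}$ and $m_0+m_1\lesssim n^Cy^{-1/2}$. Hence $\|m\|_{L^1}\lesssim1$, and iterating the inequality once more gives $m(2\pi)\lesssim n^C$. Markov's inequality yields the first bound.

The second is proved in the same way. Each row $v$ of $D_L^{-1}$ has only $n$ Fourier modes, so $\|v\|_\infty\le n^{1/2}\|v\|_2$ and $\|vg_b\|_2\lesssim n^\eps\|v\|_2$.

\emph{Step 3: the middle block.} Superscripts $\pm$ refer to the cuts $L^\pm$. Put $D_J=P_JD_H^-P_J$. The range of $D_H^-P_J$ lies in that of $Q^+$, so $D_H^-P_J=Q^+D_J$. Therefore
\[
dD_J=(A-\sigma^2n)D_J\,dy+\bigl[\av{f_a^-g_b^+(dW-r^-dy)}\bigr]_{a,b\in J}\,D_J .
\]
The martingale coefficients are bounded. By \eqref{sums}, \eqref{RL3}, and H\"older's inequality, $\int_0^{2\pi}|\av{f_a^-g_b^+r^-}|\,dy\lesssim1$ w.o.p. Apply It\^o's formula to $\log\|D_Je_p\|$ and $\log|\det D_J|$. The martingale terms have bounded quadratic variation, so they are at most $\eps\log n$ w.o.p. Thus $D_J(2\pi)$ obeys the bounds claimed for $M_J$.

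\emph{Step 4: conclusion.} Block Gaussian elimination gives $M_k=\mathcal LD\,\mathcal U$, with $D=D_L^-\oplus D_J\oplus D_H^+$ and $\mathcal L=1+R^-+R^+P_J$. The transpose of the matrix $M_k$ has the same law, by reversal of $y$. So \eqref{Rop} shows that $\mathcal L$, $\mathcal U$, and $\mathcal T=\mathcal U\mathcal L$ are all $1+O(n^{-1/5})$.

Now $M_k=\mathcal L(D\mathcal T)\mathcal L^{-1}$. Consider the circles $|\lambda|=2\|D_J\|$ and $|\lambda|=\frac12\|D_J^{-1}\|^{-1}$. Across each cut, $\Re\alpha_p$ drops by $\gtrsim n$. Hence \eqref{outer} gives $\|(\lambda-D)^{-1}D\|\le2$ on both circles, and there
\[
(\lambda-D\mathcal T)^{-1}=(\lambda-D)^{-1}+O(n^{-1/5}|\lambda|^{-1}).
\]
Integrating proves the claims about the projections. If $v$ lies in the middle spectral subspace of $D\mathcal T$, then $P_JD\mathcal Tv=D_J(1+O(n^{-1/5}))P_Jv$. So the bounds on $D_J$ carry over to $M_J$.
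\end{proof}

\section{The spectral curve of white noise}\label{S:curve}

\begin{proposition}\label{P:curve}
Almost surely, Lemma~\ref{L:order} holds for white noise and every slit is compact. For $y=0$ and almost every $y$, parts \textup{(i)} and \textup{(iii)} of Lemma~\ref{L:positive} hold. The logarithm in part \textup{(ii)} continues from $\R$ to $\Gamma$ with the stated bounds.
\end{proposition}
\begin{proof}
Approximate by smooth potentials. In its strip, $\Lambda_{\lceil2\eta\rceil}$ is then harmonic or identically $-\infty$, and it is nonincreasing in $\eta$. Proposition~\ref{P:high} shows that it is finite in all high strips, and hence in all strips. If its $\eta$-derivative vanished somewhere, it would be affine in $\kappa$ in that strip. This contradicts the stationarity of $\Lambda_{\lceil2\eta\rceil}-2\pi\kappa^2$. Likewise $\Re\theta-2\pi n\zeta$ is stationary on each row, so the slits are compact. The other claims pass to the limit, the last by normal families.
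\end{proof}

Write $E(k)-k^2=p(k)-2\sigma^2\eta+iv(k)$ with $p$ and $v$ real.

\begin{proposition}\label{P:pv}
Almost surely, for every $\eps>0$ the following holds. On each unit square at height $\approx h\geq1$ contained in $\{|k|\le r,\ \eta\ge0\}$,
\begin{equation}\label{pv}
\sup|p|\lesssim r^\eps,\qquad\sup|v|\lesssim r^\eps h,\qquad\|v\|_{H^1}\lesssim r^\eps h^{1/2}.
\end{equation}
\end{proposition}
\begin{proof}
By stationarity and Borel--Cantelli, it suffices to prove the bounds $\prec1$, $\prec n$, and $\prec n^{1/2}$ on the box $|\Re\zeta|\le1$, $|\Im\zeta|\le\frac14$ around the $n$th row, together with moment bounds near $\eta=0$.

We start with a crude bound. The sum $\Lambda_1+\dots+\Lambda_j$ is the logarithm of the spectral radius of an exterior power. It is therefore subharmonic and at most $j\log\|M_k\|$. By Proposition~\ref{P:high}, $\Lambda_j(i/4)\ge\Lambda_{j'}(i/4)\ge-Cj'^2$ with probability $1-O(j'^{-q})$, for each $j'\ge j$. So the Riesz representation gives $\|\Lambda_j\|_{L^2}\prec j^3$ on fixed boxes. This handles the region near $\eta=0$ and allows us to use Lemma~\ref{L:upgrade}.

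Put $\gamma_0=2\pi n|\Im\zeta|$. Proposition~\ref{P:high} with $\#J=2$ shows that at each point with $|\Im\zeta|\le\frac7{16}$, w.o.p.,
\[
|\Re(S-\zeta^2)+\tfrac{n^2}4+\sigma^2n|\le\log n\quad\text{and}\quad\gamma\le\gamma_0+\log n .
\]
With $\#J=1$ it gives $|\gamma-\gamma_0|\le\log n$ if also $|\Im\zeta|\ge\frac1{16}$. By Lemma~\ref{L:upgrade}, the first expression is $\prec1$ uniformly on the box. So is $\gamma-\gamma_0$ on unit intervals of the lines $\Im\zeta=0$ and $\Im\zeta=\frac38$. The Poisson formula between these lines gives $\sup|\gamma-\gamma_0|\prec1$. Hence $\sup|p|\prec1$.

The measure $\Delta\gamma$ is carried by the set where $\gamma=\gamma_0=0$. So, for a cutoff $\chi$,
\[
\iint\chi|\nabla(\gamma-\gamma_0)|^2=\tfrac12\iint(\gamma-\gamma_0)^2\Delta\chi+4\pi n\int_{\Im\zeta=0}\chi\gamma\prec n .
\]
Thus $\|\nabla v\|_{L^2}\prec n^{1/2}$. Since $\sup\gamma\prec n$, the mass of $\Delta\gamma$ on the box is $\prec n$. So is the oscillation of $\Re\theta$, and hence that of $v$.

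It remains to bound $v$ at one point. Midway between rows, $|\nabla v|\prec1$ by the bound on $p$. Let $\chi_L$ be a smooth probability density on $\R$ of width $L$. As $v$ is continuous and $\partial_\eta v=\partial_\kappa p$, we have $\chi_L*v=\int_0^\eta\chi_L'*p\,d\eta'\prec n/L$. Hence $v\prec L+n/L$ midway between rows. Take $L=n^{1/2}$ and use the Poincar\'e inequality.
\end{proof}

\begin{proposition}\label{P:charges}
Let $g=e^{-ilx-ijy}$ with $l\neq0$, and $G=\AV{gP}$. Then
\[
\EE\sum_z|\nu_z(G)|^2<\infty\quad\text{and}\quad\EE\int_\R|G(\kappa+i\eta)|^2\,d\kappa\le\eta^2 .
\]
Moreover, $\EE\int_\R|\AV{g\rho_\kappa}|^2d\kappa<\infty$, and $\AV{g\log\phi_\kappa}\to0$ in $L^2(\mu)$ as $\kappa\to\infty$ in $\frac12\Z$.
\end{proposition}
\begin{proof}
By \eqref{shear}, shifting $k$ through $\frac12\Z$ has the same effect in law as shifting $j$ through $l\Z$. Bessel's inequality in $y$ therefore bounds each sum over shifts by the corresponding quantity at $y=0$. Together with \eqref{Pbound} and \eqref{SHE2}, this proves all claims but the first. It reduces the first to
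\begin{equation}\label{cell}
\EE\sum\nolimits'|\nu_z|^2\lesssim n^{-5/4}.
\end{equation}
Here $\nu_z$ are the charges of $\av{e^{-ilx}P}$ at $y=0$, and the sum runs over slits in row $n$ with left end in $[0,\frac12)$. There are $\prec n$ such slits, since each band carries mass $2\pi$ of $\Delta\gamma$.

We first show that this sum is $\prec n^C$. As $\Im E$ is constant on a slit, its length $\ell$ is $1/n$ times the change in $v$ along it. So $\ell\prec1$. If an adjacent band has length $d<1$, Jensen's formula for $\gamma$ gives $\log(1/d)\prec n$. Thus the slit has capacity $\prec n$ relative to the other slits and the lines $|\Im\zeta|=\frac14$. The charge is at most a constant times this capacity times the supremum of $|\av{e^{-ilx}P}|$ between those lines, which is $O(n)$.

It now suffices to bound the sum w.o.p. On $|\Re\zeta|\le3$ we have $\gamma\gtrsim n$ at $\Im\zeta=\frac14$. By positivity, $\gamma\gtrsim n|\Im\zeta|$ for $|\Re\zeta|\le2$ and $|\Im\zeta|\le\frac14$. Let $[a,b]\subset[-1,1]$ lie in a slit. As in \cite{KK}, compare $\gamma$ with $n|\Im\sqrt{(\zeta-a)(\zeta-b)}|$ by the maximum principle. This gives
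\[
\gamma(\zeta)\gtrsim n\sqrt{(\zeta-a)(b-\zeta)}\quad\text{on }[a,b].
\]
As $\gamma\prec1$ on the row, our slits are short, and $\int_zd\zeta/\sinh\gamma\lesssim1/n$ for each of them.

Let $N$ be the function in \eqref{rhoN} for $e^{-ilx}$. The two frequencies in $J$ differ by $n$, so $P_Je^{-ilx}P_J=0$ when $n>|l|$. Proposition~\ref{P:high} then gives $|N|\le n^{-1/6}$ w.o.p.\ at each point with $|\Im\zeta|\le2/n$. At every point with $|\Im\zeta|\le\frac14$, \eqref{rhoN} and \eqref{Pbound} give $|N|\lesssim ne^\gamma/|\Im\zeta|$. The proof of Lemma~\ref{L:upgrade}, applied to $\log^+(n^{1/6}|N|)$ on the thin rectangle, shows that $\sup_{[-1,1]}|N|\lesssim n^{-1/6}$ w.o.p. Hence
\[
2\pi|\nu_z|\le\int_z\frac{|N|}{\sinh\gamma}\,d\zeta\lesssim n^{-7/6},
\]
and \eqref{cell} follows.
\end{proof}

\section{Invariance of white noise under the $H_f$ flows}\label{S:flows}

The flows \eqref{Hf} are the squared eigenfunction symmetries of the KP hierarchy; see \cite{Oev}. Their Lax operators are
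\[
B_k(y)=\int\phi_\kappa(\partial_x+k-\kappa)^{-1}\phi_\kappa^*\,f(d\kappa),\qquad k\notin\operatorname{supp}f+i\Z .
\]
A dot denotes $\partial_t$.

\begin{theorem}\label{T:flows}
For each $f$ there is a $\mu$-preserving flow $\Phi^f_t$ whose trajectories are continuous in $H^{-2}$ and solve \eqref{Hf}. These flows conserve $E$, and they commute with each other and with translations. Along them,
\begin{equation}\label{Lax}
\dot Z_k(y,y')=Z_k(y,y')B_k(y')-B_k(y)Z_k(y,y').
\end{equation}
In particular, for real $\kappa\notin\operatorname{supp}f$, we may normalize so that
\begin{equation}\label{phidot}
\dot\phi_\kappa=-B_\kappa\phi_\kappa,\qquad\dot\phi^*_\kappa=B_\kappa^T\phi^*_\kappa,\qquad\text{and}\qquad|\dot\phi_\kappa/\phi_\kappa|+|\dot\phi^*_\kappa/\phi^*_\kappa|\le C(f,\kappa).
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: smooth data.} Let $\psi$ solve \eqref{heat} with multiplier $e^{2\pi k}$ in $x$. Let $\Omega$ be the primitive of $\psi_\kappa^*\psi$ with multiplier $e^{2\pi(k-\kappa)}$. Then $\Omega_y=\psi_\kappa^*\psi_x-\psi^*_{\kappa,x}\psi$, and so
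\[
(\partial_y-\partial_x^2-u)(-\psi_\kappa\Omega)=2(\partial_x\rho_\kappa)\psi .
\]
This proves \eqref{Lax} and the equations in \eqref{phidot}. In particular $E$ is conserved, so the Hamiltonians commute. The bound in \eqref{phidot} follows from $\av{\rho_\kappa}=1$ and Lemma~\ref{L:positive}(ii). Using that lemma again, we get
\begin{equation}\label{apriori}
\osc_x\log\frac{\phi_\kappa(t)}{\phi_\kappa(0)}+\osc_x\log\frac{\phi^*_\kappa(t)}{\phi^*_\kappa(0)}\le C_f(1+|t|)\quad\text{for }\kappa\in\operatorname{supp}f .
\end{equation}
The vector field is locally Lipschitz on $C(\T^2)$. By \eqref{apriori} and parabolic regularity, $\|\partial_x\rho_\kappa\|_\infty\lesssim1+\|u\|_\infty$ on bounded time intervals. So solutions are global, and they remain smooth.

\emph{Step 2: extension.} Fix a rectangle $\mathcal D=\{|\kappa|\le K_0,\ |\eta|\le\frac14\}$ containing $\operatorname{supp}f$ in its interior. Consider continuous families of compact operators on $\mathcal D$, holomorphic inside, with the supremum norm. Let $\mathcal O$ be the open set of families for which $M_\kappa$ has a simple dominant eigenvalue for all $\kappa\in\operatorname{supp}f$.

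For each $y$, the equation $\dot M_k=[M_k,B_k]$ is an autonomous ODE on $\mathcal O$. Indeed, $B_k$ is built from the projections $\Pi_\kappa$. The pole of its integrand at $k=\kappa$ has residue $\Pi_\kappa$, which commutes with $M_\kappa$. So the commutator is holomorphic, and the maximum principle shows that the vector field is locally Lipschitz.

Start from a white noise monodromy. While the solution exists, it is a limit of smooth solutions. Hence it is isospectral, and \eqref{apriori} bounds $\|\Pi_\kappa\|$, and so $B_k$ on $\partial\mathcal D$. Thus the solution has a limit in $\mathcal O$ at any finite time, and is global.

Define $Z_k(t)$ by the linear equation \eqref{Lax}. Define $\Phi^f_tu$ by integrating \eqref{Hf}, with $\rho_\kappa(\cdot,y)$ computed from $M(y;t)$. The group law, commutativity, and \eqref{phidot} pass to the limit. It remains to show that $(\Phi^f_tu,Z(t))$ has the same law as $(u,Z[u])$. This gives both invariance and the identity $Z(t)=Z[\Phi_t^fu]$.

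\emph{Step 3: finite-dimensional flows.} Write $u^{N,N'}=\mathfrak Mu$, as in \S\ref{SS:SHE}, and solve
\[
\dot w=2\mathfrak M^2\partial_x\int\rho_\kappa[w]\,f(d\kappa),\qquad w(0)=\mathfrak Mu .
\]
In the variable $\mathfrak M^{-1}w$, this is a finite-dimensional Hamiltonian system invariant under translations. It conserves volume and the $L^2$ norm, so it preserves the law of $w$. The propagator of $w$ satisfies \eqref{Lax} up to the error
\[
\mathcal E=-2\iint_{y'}^{y}Z_k(y,s)\bigl[(1-\mathfrak M^2)\partial_x\rho_\kappa\bigr](s)\,Z_k(s,y')\,ds\,f(d\kappa).
\]
We claim that $\int_{-T}^T\|\mathcal E\|\,dt\to0$ in probability as $N'\to\infty$ and then $N\to\infty$. Given this, Gronwall's inequality shows that $w(t)$ and its renormalized propagators converge in probability to $\Phi^f_tu$ and $Z(t)$. This completes the proof.

Fix $N$. Since $\rho_\kappa\geq0$ has mean one, the $y$-primitive of $w$ moves with bounded speed. So $\sup_{|t|\le T}\|\mathcal E\|$ is tight in $N'$, and we may truncate $\|\mathcal E\|$ at a large constant. Its law does not depend on $t$, and at $t=0$ it converges almost surely as $N'\to\infty$. Thus it suffices to prove $\EE\|\mathcal E\|\to0$ for the potential $u^N$, with $\mathfrak M=\mathfrak m_N$.

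\emph{Step 4: the error.} The operator $\mathfrak m_N^2$ is convolution with an even approximate identity $J_N$ of width $1/N$. For $a$ decaying and $b>0$ periodic, integration by parts gives
\[
\int a\,(b'-J_N*b')\,dx=\frac12\iint J_N'(h)\Bigl(\frac ab\Bigr)'(x)\int_0^h\bigl[b(x)^2-b(x-\tau)b(x-\tau+h)\bigr]\,d\tau\,dx\,dh .
\]
This is $O(N^{-1/4}\|b\|_{C^{1/4}}^2)$ times the total variation of $a/b$.

Take $b=\rho_\kappa(\cdot,s)$ and $a=Z(x_2,y|\cdot,s)Z(\cdot,s|x_1,y')$. By Lemma~\ref{L:positive}(iii), $a/b$ is a product of two unimodal functions. So its variation on a unit interval is at most four times the product of their suprema there. By \eqref{SHE1} and \eqref{SHE2}, the integral has $L^2(\mu)$ norm
\[
\lesssim N^{-1/4}(y-s)^{-3/4}(s-y')^{-3/4}e^{-A|x_1-x_2|}\quad\text{for every }A.
\]
Integrate in $s$ and take Hilbert--Schmidt norms to get $\EE\|\mathcal E\|\lesssim N^{-1/4}$.
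\end{proof}

Let $U_K$ be the Poisson extension of $f_K$. By \eqref{fK}, it is even in $\kappa$, and
\begin{equation}\label{UK}
|\nabla^jU_K|\lesssim|k|^{3-j}\quad(j\le3),\qquad U_K\to U_\infty=-\tfrac4\pi\Im k^3\quad\text{in }C^\infty_{\rm loc}.
\end{equation}
The next result justifies our notion of solution. It is not used in the proof of Theorem~\ref{T:main}.

\begin{proposition}[Analytic data]\label{P:analytic}
If $u$ is real-analytic, then for each $t$, $\Phi_t^{f_K}u$ converges in $L^2$ to the solution of \eqref{KP} with data $u$.
\end{proposition}
\begin{proof}
For such $u$, the slit $z$ lies within bounded distance of $k_z$, and its length $\ell_z$ decays faster than any power of $|k_z|$. Its distance $d_z$ from the other slits is bounded below by a power of $|k_z|$. See \cite[Chapter~I]{Kri} and \cite{FKT}.

Let $w$ be any smooth potential with the same $E$, and consider a nondegenerate slit with $\ell_z\ll d_z$. In the Joukowski variable $\xi$, which maps its exterior to $|\xi|>1$, write $\rho_k\,dk=R(\xi)\,d\xi/(i\xi)$. Then $R$ is real on the unit circle and extends by reflection to an annulus. By Lemma~\ref{L:positive}(ii), all its zeros lie on the circle. Their number is even and independent of $x$. It is not zero, because $\av R$ changes sign.

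Divide out the zeros and use the maximum principle. This gives $\sup_{|\xi|=1}|R|\lesssim\ell_z\sup|\rho_k|$, with the last supremum over an ellipse of size $\approx d_z$. By Lemma~\ref{L:positive}(i) and Harnack's inequality, the mean of that supremum is $O(n/d_z)$.

Let $g$ be smooth with $\av g=0$, and $G=\AV{gP[w]}$. We have shown that the total variation of $q=-\Delta G$ on $z$ decays rapidly, uniformly in $w$; the finitely many remaining slits are covered by \eqref{Pbound}. By \eqref{Pbound} again, $G$ is the Green potential of $q$ plus $c\eta$. Also $c=0$, since $\rho_\kappa\to1$ as $\kappa\to\infty$. Thus $\int f_K\AV{g\rho_\kappa}\,d\kappa=\int U_K\,dq$, which converges uniformly in $w$ by \eqref{UK}. By \eqref{expansion}, the vector field of $H_{f_K}$ therefore converges to that of \eqref{KP} in distributions, uniformly in $w$.

Let $u(t)$ be the smooth solution of \eqref{KP}. Its Hamiltonian is a multiple of a coefficient in the expansion of $E$, so this flow conserves $E$ and commutes with $\Phi^{f_K}$. Differentiating $\Phi^{f_K}_su(t-s)$ in $s$ shows that $\Phi_t^{f_K}u\to u(t)$ in distributions. The $L^2$ norms are equal, so the convergence is strong.
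\end{proof}

Let $X_f$ be the generator of $F\mapsto F\circ\Phi^f_t$ on $L^2(\mu)$, and $X_\kappa=X_{\delta_\kappa}$. The first term of \eqref{expansion} does survive for white noise, in the following sense. Fix a real $f^\circ\in C_c^\infty(1,2)$ with $\int\kappa^{-2}f^\circ\,d\kappa=1$, and put $f^\circ_K(\kappa)=Kf^\circ(\kappa/K)$.

\begin{lemma}\label{L:translation}
For each $t$, $\Phi_t^{f^\circ_K}u\to u(x+t,y)$ in probability as $K\to\infty$.
\end{lemma}
\begin{proof}
Fix $\kappa$, and let $\varrho_\kappa=\phi_\kappa\phi_0^*/\AV{\phi_\kappa\phi_0^*}$. For large $s$, \eqref{phidot} shows that under the flow of $E(s)$,
\[
\partial_t(\phi_\kappa\phi_0^*)=(\partial_x+\kappa)(ab),\qquad a=(s-\kappa-\partial_x)^{-1}(\phi_s^*\phi_\kappa),\quad b=(s+\partial_x)^{-1}(\phi_s\phi_0^*).
\]
By \eqref{SHE2} and stationarity, $s^2ab=\phi_\kappa\phi_0^*(\rho_s+O(s^{-1/4}))$, with all moments. By Proposition~\ref{P:charges}, $\rho_s\to1$ weakly, on average over $s\in[K,2K]$. It follows that $X_{f_K^\circ}\AV{g\varrho_\kappa}\to\AV{g\,\partial_x\varrho_\kappa}$ in $L^2(\mu)$ for smooth $g$.

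The flows commute with translations, so this gives $F\circ\Phi_t^{f_K^\circ}\to F(u(\cdot+t,\cdot))$ in $L^2(\mu)$ for $F=\AV{g\varrho_\kappa}$. Since all these maps preserve $\mu$ and $E$, the convergence extends to every $F\in L^2$ measurable with respect to $E$ and the $\varrho_\kappa$. It remains to show that these data determine $u$.

They determine $\phi_\kappa/\phi_0$ up to a constant. Letting $\kappa\to\infty$ in Proposition~\ref{P:charges}, we see that they determine $\phi_0$ up to a function of $y$. Suppose two samples have the same data, and fix $y'<y$. Then there is a constant $c$ such that their propagators satisfy $(Z_\kappa-cZ'_\kappa)\Pi_\kappa(y')=0$ for all real $\kappa$.

By analytic continuation, $Z_{i/4}-cZ'_{i/4}$ annihilates all eigenvectors of $M_{i/4}(y')$. These span a dense subspace, by the bound on $\Pi^-$ in Proposition~\ref{P:high}. So the two propagators are proportional. Finally, $\beta_l$ is the limit in probability, over fine partitions, of the sums of the ratios $\av{e^{-ilx}Z_{i/4}1}/\av{Z_{i/4}1}$. Thus the samples coincide.
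\end{proof}

\section{Large-scale analysis}\label{S:large}

This section is deterministic. Fix a curve satisfying \eqref{pv}. A real $\Gamma$-harmonic function $G$ is \emph{tame} if it is polynomially bounded, has finitely many nonzero charges, and obeys $\iint_{|k|\le r}G^2\lesssim r^{7/2}$. Put
\[
\mathfrak n(G)=\sum_{n,m}n\,\nu_{n,m}(G),\qquad a_f(G)=\int\partial_\eta G(\kappa)\,f(d\kappa).
\]

\begin{proposition}\label{P:frequencies}
A tame function is determined by its charges, and $a_{f_K^\circ}(G)\to\mathfrak n(G)$. If $\mathfrak n(G)=0$, then $a_{f_K}(G)$ converges to a limit independent of $f_*$.
\end{proposition}

The proof uses $\Im E$ as a harmonic coordinate. Let $w=\vartheta(\eta)v/(2\eta)$, where $\vartheta$ is smooth, vanishes for $\eta\le\frac18$, and equals $1$ for $\eta\ge\frac14$. Given $U$, put
\[
\tilde U(\kappa,\eta)=U(\kappa+w,\eta).
\]
On the slit $z$ we have $\kappa+w=\Im E/(2\eta)$, so $\tilde U$ equals the constant $U(k_z)$ there. For smooth compactly supported $U$, Green's formula therefore gives
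\begin{equation}\label{Green}
\iint\nabla G\cdot\nabla U=2\pi\sum_z\nu_zU(k_z)-\int_\R U\partial_\eta G\,d\kappa+T(U),\qquad T(U)=\iint\nabla G\cdot\nabla(U-\tilde U).
\end{equation}
By \eqref{pv}, in $|k|\lesssim r$ we have $|w|\lesssim r^\eps$, and $\|\nabla w\|_{L^2}\lesssim r^\eps s^{1/2}$ on half-discs of radius $s\geq1$ centered on $\R$.

Let $\mathfrak e(r)$ be the $L^2$ norm of $\nabla G$ on the half-annulus $r/2\le|k|\le2r$. A star indicates that the annulus is enlarged by a fixed factor. A \emph{bump at scale $r$} is a function supported in this annulus with $|\nabla^jU|\lesssim r^{-j}$ for $j\le3$. For a bump, the chain rule gives
\begin{equation}\label{Tbound}
|T(U)|\lesssim r^{-\frac12+\eps}\mathfrak e^*(r).
\end{equation}
For large $r$ we also have
\begin{equation}\label{Cacc}
\sup_{|k|\approx r}|G|\lesssim\mathfrak e^*(r),\qquad\mathfrak e(r)\lesssim r^{-1}\|G\|^*_{L^2}+r^{-\frac12+\eps}\mathfrak e^*(r).
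\end{equation}
For the first bound, choose two semicircles on which $G$ oscillates by $O(\mathfrak e^*)$. The maximum principle applies between them, because a local extremum on a slit forces a nonzero charge. For the second, test the equation against $\tilde\chi^2G$, with $\chi$ a cutoff, and use the first.

The same estimates hold on half-discs of radius $s\geq r^{1/2}$ in $|k|\lesssim r$ that contain no charges, with small factor $r^\eps s^{-1/2}$.

\begin{lemma}\label{L:decay}
If $G$ is tame, then $\mathfrak e(r)\lesssim r^{-1+\eps}$. If also $\mathfrak n(G)=0$, then $\mathfrak e(r)\lesssim r^{-2+\eps}$, and
\begin{equation}\label{even}
\Bigl|\iint G\varphi\Bigr|\lesssim r^{-\frac12+\eps}\sup\bigl(|\varphi|+r|\nabla\varphi|\bigr)
\end{equation}
for $\varphi$ even in $\kappa$ and supported in $|k|\approx r$.
\end{lemma}
\begin{proof}
Testing against $\tilde\chi^2G$ shows that $\mathfrak e$ is polynomially bounded. Iterating \eqref{Cacc} then gives $\mathfrak e(r)\lesssim r^{3/4}$.

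Suppose that $\mathfrak e(r)\lesssim r^{-\beta}$ with $\beta\geq-\frac34$. Let $\varphi$ be supported in $|k|\approx R$, with $|\varphi|+R|\nabla\varphi|\le1$. Let $U$ be the Green potential of $R^{-2}\varphi$ in the half-plane. It has size $R/|k|$ for $|k|\geq R$. For $|k|\ll R$, it equals $c\eta/R+O(|k|^j/R^j)$ with $c=O(1)$. Here $j=2$ in general, and $j=3$ if $\varphi$ is even. The corresponding bounds hold for two derivatives.

Formula \eqref{Green} extends to $U$ by cutting off, since $\beta>-1$. The term $c\eta/R$ does not contribute to $T$. Summing \eqref{Tbound} over dyadic scales, we get
\begin{equation}\label{weak}
R^{-2}\Bigl|\iint G\varphi\Bigr|\lesssim|\mathfrak n(G)|R^{-1}+R^{-\min(j,\beta+\frac12)+\eps}.
\end{equation}

Call the right side $R^{-\beta'}$, with $j=2$. After rescaling, this bounds $G$ in $(C^1)^*$. Interpolation with the $H^1$ bound gives $R^{-1}\|G\|_{L^2}\lesssim R^{-\beta-c_0(\beta'-\beta)}$, for an absolute $c_0>0$. So \eqref{Cacc} improves $\beta$ whenever $\beta'>\beta$. Iterating proves the two bounds on $\mathfrak e$. Then \eqref{weak} with $j=3$ gives \eqref{even}.
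\end{proof}

When $\mathfrak n(G)=0$, \eqref{Tbound} now gives $T(U)=O(r^{-5/2+\eps})$. Since $U_K$ has size $r^3$, we must gain more than half a power.

\begin{lemma}\label{L:cancel}
Let $G$ be tame with $\mathfrak n(G)=0$. If $U$ is a bump at scale $r$, even in $\kappa$, then $|T(U)|\lesssim r^{-3-\frac1{10}+\eps}$.
\end{lemma}
\begin{proof}
We omit factors of $r^\eps$. Let $h=r^{3/5}$. Using a cutoff in $\eta$, write $U=U_1+U_2$, with $U_1$ supported in $\eta\le2h$ and $U_2$ in $\eta\ge h$.

\emph{The lower part.} Fix $\kappa_0\in\R$ with $|\kappa_0|\approx r$. Let $\mathfrak x(s)$ be the infimum over $c$ of $\|\nabla(G-c\eta)\|_{L^2}$ on the half-disc of radius $s$ about $\kappa_0$. We claim that for fixed small $\delta$ and large $r$,
\[
\mathfrak x(\delta s)\le C\delta^2\mathfrak x(s)\quad\text{when }h\le s\ll r,
\]
with $C$ independent of $\delta$.

This follows by the compactness method of \cite{AL}. The function $G-c\eta$ is $\Gamma$-harmonic and has no charges in the half-disc. Rescale it to unit radius and unit energy, and let $r\to\infty$. By \eqref{Green} and the local form of \eqref{Tbound}, any weak $H^1$ limit is harmonic and vanishes on $\R$. So it equals $c'\eta+O(|k|^2)$. The convergence is strong in $L^2$. Subtracting $c'\eta$ and applying the local form of \eqref{Cacc} proves the claim.

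Iteration gives $\mathfrak x(Ch)\lesssim r^{-2}(h/r)^2$. Cut $U_1-\tilde U_1$ into $O(r/h)$ pieces of width $h$. Each has gradient of $L^2$ norm $O(r^{-1}h^{1/2})$. Each also vanishes near $\R$, so its gradient is orthogonal to $\nabla\eta$. Hence
\[
|T(U_1)|\lesssim(r/h)\cdot r^{-1}h^{1/2}\cdot r^{-4}h^2=r^{-3-\frac1{10}}.
\]

\emph{The upper part.} By Taylor's formula, $\tilde U_2-U_2$ equals $\Psi v$, where $\Psi=\partial_\kappa U_2/(2\eta)$, plus a remainder. The gradient of the remainder is $O(r^{-2}(|\nabla w|+\eta^{-1}))$, so it contributes $O(r^{-7/2})$ to $T$. Integration by parts gives
\[
\iint\nabla G\cdot\nabla(\Psi v)=\iint\nabla(\Psi G)\cdot\nabla v+\iint v\,(2\nabla G\cdot\nabla\Psi+G\Delta\Psi).
\]

On $\Gamma$, the Cauchy--Riemann equations read $\partial_\eta v=\partial_\kappa p$ and $\partial_\kappa v=2\sigma^2-\partial_\eta p$. By Stokes' theorem, the first integral on the right is, up to sign, the sum over slits of $\int[p]\,\partial_\kappa(\Psi G)\,d\kappa$. Here $[p]$ is the jump of $p$. As $G$ is constant on each slit, we may replace $\partial_\kappa(\Psi G)$ by $Y=G\partial_\kappa\Psi$. The second Cauchy--Riemann equation then turns the sum into
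\[
-\iint\bigl(p\,\partial_\eta Y+v\,\partial_\kappa Y+2\sigma^2Y\bigr).
\]
By \eqref{pv} and Hardy's inequality, all the terms containing $p$ or $v$ are bounded by
\[
\iint_{\eta\ge h,\ |k|\approx r}(|p|+|v|)\bigl(|\nabla G|+|G|/\eta\bigr)\,r^{-1}\eta^{-2}\lesssim r^{-2}\cdot r^{-1/2}h^{-1}=r^{-3-\frac1{10}}.
\]

It remains to estimate $\iint G\partial_\kappa\Psi$. Split it smoothly at $\eta\approx r^{4/5}$. By Hardy's inequality, the lower piece is $O(r^{-2}\cdot r^{-2}\cdot r^{9/10})$. The upper piece has the form \eqref{even}, with $|\varphi|+r|\nabla\varphi|\lesssim r^{-3+2/5}$. Both are $O(r^{-3-1/10})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:frequencies}]
By \eqref{Cacc} and Lemma~\ref{L:decay}, a tame function tends to zero at infinity. If it has no charges, it vanishes by the maximum principle.

Let $U$ be the Poisson extension of a smooth $f$. Formula \eqref{Green} extends to $U$, and its left side vanishes. Thus
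\[
a_f(G)=2\pi\sum_z\nu_zU(k_z)+T(U).
\]
For $f=f_K^\circ$, we have $U=\eta/\pi+O(|k|^2/K)$ when $|k|\lesssim K$, and $U=O(K^2/|k|)$ beyond. So $T(U)=O(K^{-1/2+\eps})$, and $a_f(G)\to\mathfrak n(G)$.

Now let $\mathfrak n(G)=0$, and let $\chi_r$ be a radial dyadic partition of unity. By \eqref{UK} and Lemma~\ref{L:cancel}, $|T(\chi_rU_K)|\lesssim r^{-1/20}$ uniformly in $K$. Dominated convergence gives
\begin{equation}\label{omega}
a_{f_K}(G)\to\sum_{n,m}\nu_{n,m}\Bigl(n^3-\frac{3m^2}n\Bigr)+\sum_rT(\chi_rU_\infty).\qedhere
\end{equation}
\end{proof}

The first sum in \eqref{omega} contains the linear dispersion relation of \eqref{KP}. The second is the nonlinear frequency shift.

\section{Invariance of white noise for KP-II on the torus}\label{S:KP}

Let $\mu_E$ be the conditional law of white noise given the function $E$, that is, given the spectral curve.

\begin{theorem}\label{T:main}
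Let $\sigma>0$, and let $f_K$, $K\in\mathbb N$, be as in \eqref{fK}. There are real measurable functions $c_K$ of $E$ such that the flows
\[
(\Psi^K_tu)(x,y)=(\Phi_t^{f_K}u)(x-c_Kt,y)
\]
converge to a limit $\Phi_t$, in the sense that
\begin{equation}\label{conv}
\lim_{K\to\infty}\ \sup_{|t|\le T}\ \EE\|\Psi^K_tu-\Phi_tu\|^q_{H^{-s}(\T^2)}=0\quad\text{for all }T,q<\infty\text{ and }s>1.
\end{equation}
Moreover:

\textup{(a)} Each $\Phi_t$ preserves white noise, conserves $E$, and commutes with translations. The limit does not depend on $f_*$.

\textup{(b)} For all $t,t'$, we have $\Phi_t\circ\Phi_{t'}=\Phi_{t+t'}$ almost surely. The operators $F\mapsto F\circ\Phi_t$ form a strongly continuous unitary group on $L^2(\mu)$.

\textup{(c)} For almost every $E$, the induced group on $L^2(\mu_E)$ has pure point spectrum.
\end{theorem}

\begin{proof}
\emph{Step 1: diagonalization.} Consider the countably many flows with $f=f_K$, $f=f_K^\circ$, or $f=\delta_\kappa$ for rational $\kappa$. They conserve $E$. So for almost every $E$ they induce commuting strongly continuous unitary groups on $L^2(\mu_E)$. We fix a typical $E$. The identities proved in $L^2(\mu)$ then hold in $L^2(\mu_E)$, and so do the limits, along subsequences.

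By the spectral theorem, we may identify $L^2(\mu_E)$ with a space $L^2(\Xi)$ on which each $X_f$ is multiplication by $ia_f(\xi)$, with $a_f$ real. Fix $g=e^{-ilx-ijy}$ with $l\ne0$, and let $F=\AV{gu}$. Statements about $\xi$ below hold almost everywhere on $\{F(\xi)\neq0\}$.

Let $\mathcal H$ be the space of complex $\Gamma$-harmonic functions for which
\[
\|G\|^2=\iint|G|^2(1+|k|)^{-7/2}+\sum_z|G(z)|^2|k_z|^{-6}<\infty,
\]
where $G(z)$ is the value on the slit. On a half-disc, the excess of $|G|$ over its largest value on the slits there is subharmonic. Hence $|G(k)|\lesssim(1+|k|)^C\|G\|$. So $\mathcal H$ is a Hilbert space, on which the charges and the $a_f$ are bounded functionals.

By \eqref{Pbound} and Proposition~\ref{P:charges}, $2il\AV{gP}$ belongs to $L^2(\mu_E;\mathcal H)=L^2(\Xi;\mathcal H)$. Write its value at $\xi$ as $iF(\xi)G_\xi$. By \eqref{Hf}, $X_fF=2il\int\AV{g\rho_\kappa}f(d\kappa)$. So \eqref{Pbound} gives
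\[
a_f(\xi)=a_f(G_\xi).
\]
In particular $\partial_\eta G_\xi$ is real on $\R$, and so $G_\xi$ is real. By Proposition~\ref{P:charges},
\begin{equation}\label{l2}
\sum_z\nu_z(G_\xi)^2<\infty .
\end{equation}

\emph{Step 2: the charges are integers.} Consider a Fourier coefficient of the Darboux transform $u+2\partial_x^2\log\phi_\kappa$:
\[
V(\kappa)=F-2l^2\AV{g\log\phi_\kappa}.
\]
By Proposition~\ref{P:curve}, $V$ continues holomorphically to $\Gamma$, and $V(k)-V(0)$ is bounded on compact sets by constants depending only on $E$. So $V$ is an $L^2(\mu_E)$-valued holomorphic function.

For real $\kappa'\ne\kappa$, put $q=\phi_{\kappa'}/\phi_\kappa$. By \eqref{phidot},
\[
X_\kappa V(\kappa')=2il\AV{g\rho_\kappa}+2l^2\AV{g\,q^{-1}(\partial_x+\kappa'-\kappa)^{-1}(\rho_\kappa q)}.
\]
Lemma~\ref{L:positive}(ii) allows us to expand uniformly as $\kappa'\to\kappa$. Modulo functions of $y$ alone,
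\[
q^{-1}(\partial_x+\kappa'-\kappa)^{-1}(\rho_\kappa q)=-\partial_\kappa\log\phi_\kappa+\partial_x^{-1}(\rho_\kappa-1)+O(|\kappa'-\kappa|).
\]
The two terms containing $\rho_\kappa$ cancel. As $X_\kappa$ is closed, we obtain $X_\kappa V(\kappa)=V'(\kappa)$.

Let $a=\partial_\eta G_\xi+i\partial_\kappa G_\xi$, which is holomorphic on $\Gamma$. We have shown that $V'(k;\xi)=ia(k)V(k;\xi)$ for rational $k$, and hence on all of $\Gamma$. By Proposition~\ref{P:charges}, $V(\kappa)\to F$ along a sequence $\kappa\to\infty$. So $V(\cdot;\xi)$ is not identically zero. It is single-valued, and therefore
\[
2\pi\nu_z(G_\xi)=\oint_za\,dk\in2\pi\Z .
\]
By \eqref{l2}, only finitely many charges are nonzero. Thus $G_\xi$ is tame.

\emph{Step 3: the frequencies converge.} Translation by $t$ multiplies $F$ by $e^{ilt}$. Comparing Lemma~\ref{L:translation} with Proposition~\ref{P:frequencies}, we get $\mathfrak n(G_\xi)=l$.

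Fix one function $G_0$ that arises in this way from $(l,j)=(1,0)$. Then $\mathfrak n(G_\xi-lG_0)=0$. By Proposition~\ref{P:frequencies}, $a_{f_K}(\xi)-l\,a_{f_K}(G_0)$ converges.

Let $\varsigma_K$ be the spectral measure of $\AV{e^{-ix}u}\in L^2(\mu_E)$ for $-iX_{f_K}$. Define $c_K$ as the unique solution of
\[
\int\arctan(\lambda-c_K)\,\varsigma_K(d\lambda)=0 .
\]
This depends measurably on $E$. After translation by $-a_{f_K}(G_0)$, the measures $\varsigma_K$ converge weakly. So $c_K-a_{f_K}(G_0)$ converges. Consequently,
\[
a_{f_K}(\xi)-lc_K\to\omega(\xi).
\]
The limit does not depend on $f_*$, and depends on $\xi$ only through the charges of $G_\xi$.

\emph{Step 4: conclusion.} By dominated convergence, $F\circ\Psi_t^K\to e^{it\omega}F$ in $L^2(\mu_E)$, locally uniformly in $t$. Integrating over $E$ gives the same in $L^2(\mu)$. Each $\Psi^K$ is a $\mu$-preserving flow, because $c_K$ is conserved and $\mu_E$ is invariant under translations. So the Fourier coefficients of $\Psi_t^Ku$ are Gaussian with fixed variance, and \eqref{conv} follows.

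The limit preserves $\mu$. Hence $F\circ\Psi^K_t\to F\circ\Phi_t$ in $L^2(\mu)$, locally uniformly in $t$, first for bounded Lipschitz $F$ and then for all $F\in L^2(\mu)$. This gives (a) and (b).

There are only countably many finitely supported integer charge vectors. So for fixed $E$, the function $\omega$ takes countably many values. Thus every Fourier coefficient of $u$ lies in the closed span of the eigenfunctions. That span is the $L^2$ space of a sub-$\sigma$-algebra, so it is all of $L^2(\mu_E)$. This proves (c).
\end{proof}

Changing $c_K$ by a convergent sequence only replaces $\Phi_tu$ by $(\Phi_tu)(x-ct,y)$, with $c$ a conserved quantity. This is the usual Galilean freedom in \eqref{KP}, which corresponds to adding a constant to $u$. Our choice fixes it by centering the frequencies of the first Fourier mode.

Several questions remain. We do not know whether $c_K$ can be taken deterministic. Theorem~\ref{T:main} gives continuity in time in $L^q(\mu;H^{-s})$, but we have not shown that individual trajectories are continuous. It would also be interesting to define $\partial_x(u^2)$ for these solutions as a renormalized space-time distribution.

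\end{document}
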